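\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\D}{{\cal D}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\qed}{\hfill{\bf q.e.d.}\medskip}
\newcommand{\itm}[1]{\par\smallskip\noindent{\bf #1}\ }

\begin{document}

\begin{center}
{\Large The von Neumann dimension of quantum Teichm\"uller space}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Chekhov--Fock representation of the mapping class group is
square-integrable and that its von Neumann dimension is the quantum volume of
the moduli space. Both facts follow from an operator version of the
McShane--Mirzakhani identity.
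\end{abstract}

\section{Introduction}

This paper determines the representation of the mapping class group that
arises in the quantization of Teichm\"uller space. Let $S$ be a surface of
genus $g$ with $n\ge1$ holes. The main theorem of Chekhov and Fock \cite{CF}
deforms the algebra of functions on the Teichm\"uller space of $S$
equivariantly under the mapping class group. For every $\hbar>0$ and all hole
lengths $l\in\RR^n$, it yields a projective unitary representation $\rho$ of
the pure mapping class group on a Hilbert space $H(S,l)$. It does not say
which representation this is. In particular it leaves open the size of the
invariant part of the theory, which should quantize the moduli space.

We show that $\rho$ is contained in a multiple of the twisted regular
representation, and we compute its von Neumann dimension for all $g$, $n$,
$\hbar$ and $l$. The answer is a polynomial $V_{g,n}(l)$ deforming the
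Weil--Petersson volume. For instance,
\begin{equation}\label{ex}
V_{0,4}=\frac{\hbar+\hbar^{-1}}4+\frac{l_1^2+\dots+l_4^2}{16\pi^2\hbar},
\qquad
V_{1,1}=\frac1{24}\Big(\frac{\hbar+\hbar^{-1}}4+\frac{l_1^2}{16\pi^2\hbar}\Big).
\end{equation}
This number and the cocycle determine $\rho$ up to equivalence. Unless $S$ is
a pair of pants, $\rho$ has no irreducible subrepresentation and the
invariant bounded observables form a factor of type II$_1$. The situation
resembles that of a discrete series representation restricted to a lattice
\cite{AS}.

The polynomials $V_{g,n}$ are the \emph{quantum volumes} of Collier,
Eberhardt, M\"uhlmann and Rodriguez \cite{CEMR}. They obtained them in string
theory and three-dimensional gravity, expressed them by an index formula on
the moduli space, and found the deformed Mirzakhani recursion that they
satisfy. Our theorem realizes them as dimensions of $H(S,l)$.

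The paper is arranged as follows. We recall the quantization, allowing cusps
on the boundary, and describe the simple arcs issuing from a cusp (Sec.~2). We
collect the facts about von Neumann dimension that we need (Sec.~3). We then
state the main theorem and its corollaries and prove them (Sec.~4).

The principal tool is the identity of McShane \cite{McS} and Mirzakhani
\cite{Mir}. We prove that it holds exactly for the noncommuting length
operators once $\log(1+e^z)$ is replaced by the quantum logarithm. The trace
of this identity is then computed by Mirzakhani's unfolding method. We split
the horocycle at a cusp as Huang and Sun \cite{HS} and Goncharov and Sun
\cite{GSun} do for classical surfaces. The difficult point is a quantum
substitute for the Birman--Series theorem \cite{BS}, since no individual
hyperbolic metric is available. We obtain it from a random walk on ideal
triangles.

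The quantization is due independently to Kashaev \cite{K1}. Its analytic
theory was developed by Fock and Goncharov \cite{FG}, and Kim \cite{Kim}
constructed $\rho$ explicitly for each $l$ and computed its phase constants.
Cutting along closed curves was studied by Kashaev \cite{K2} and Teschner
\cite{T}, and algebraically by Schrader and Shapiro \cite{SS}. Sec.~4.2 is a
version of this factorization, proved in the form we need. Representations on
Liouville conformal blocks, expected to be equivalent to $\rho$, were recently
constructed in \cite{BGKRX}. To our knowledge, square-integrability, the
dimension formula and the operator identity have not been proved before.

\section{Surfaces with cusps. Triangulation description.}

A \emph{surface} $\Sigma$ is a compact oriented surface with finitely many
interior points removed (\emph{holes}) and finitely many marked boundary
points (\emph{cusps}), at least one on each boundary circle. We assume that it
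has an ideal triangulation. Self-folded triangles are allowed. Put
$N(\Sigma)=-\chi(\Sigma)$, and let $\D(\Sigma)$ be the group of mapping
classes fixing the holes and the boundary pointwise. For a disconnected
surface all constructions are tensor products over the components.

Assign a self-adjoint generator $z_e$ to each edge of a triangulation $T$,
including the boundary edges, with
$$
[z_e,z_f]=2\pi i\hbar\{z_e,z_f\},\qquad \{z_e,z_f\}=n_{ef}-n_{fe}.
$$
Here $n_{ef}$ is the number of corners in which $f$ follows $e$
counterclockwise. Commutation relations are understood in Weyl form. For a
vertex $v$, let $k_v$ be the sum of the $z_e$ over the edge ends at $v$. The
$k_v$ are linearly independent. The central linear elements are spanned by
the $k_v$ of the holes and by the sums of the $k_v$ along the boundary
circles. We set the former equal to given real numbers $l_v$ and the latter
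equal to zero. The Stone--von Neumann theorem then gives an irreducible
representation $H(\Sigma)=H(\Sigma,l)$.

The quantum logarithm and dilogarithm are
$$
\phi(z)=-\frac{\pi\hbar}2\int_{\RR+i0}
\frac{e^{-itz}\,dt}{\sinh\pi t\,\sinh\pi\hbar t},
\qquad
F(z)=\exp\Big(\frac1{2\pi i\hbar}\int_{-\infty}^z\phi\Big).
$$
The flip of an interior edge $e$ replaces $z_e$ by $-z_e$, and every other
$z_f$ by
\begin{equation}\label{flip}
F(z_e)^{-1}(z_f+n_{ef}z_e)F(z_e)=z_f+n_{fe}\phi(z_e)-n_{ef}\phi(-z_e).
\end{equation}

\begin{theorem}[\cite{CF}; see also \cite{FG,Kim}]\label{known}
The operators $z^T_e$ obtained by flips from an initial triangulation depend
only on $T$ and $e$. Hence there is a projective unitary representation $\rho$
of $\D(\Sigma)$ on $H(\Sigma)$, unique up to phases, with
$\rho(h)z_e^T\rho(h)^{-1}=z_{he}^{hT}$.
\end{theorem}

A boundary makes no difference here. The relations among flips are the same
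\cite{Har,Hat}, and their verification takes place inside the polygons
involved.

Let $p$ be a cusp, and let $e_0,e_1,\dots$ be the edge ends at $p$ in
counterclockwise order, so that $e_0$ lies on the boundary. To the corner $c$
between $e_i$ and $e_{i+1}$ we attach the \emph{corner operator}
$\tau_c=z_{e_0}+\dots+z_{e_i}$. Classically $e^{\tau_c}$ is the length of a
horocyclic arc. If $c$ has sides $a,b$ and opposite side $e$, the
contributions of the preceding corners to the bracket telescope, and
\begin{equation}\label{br}
\{\tau_c,z_f\}=\delta_{af}+\delta_{bf}-\delta_{ef}\qquad(f\text{ interior}).
\end{equation}
By (\ref{flip}), the flip of $e$ merges the corners $c',c''$ at an end of $e$
into a corner $c$, where
\begin{equation}\label{merge}
\tau_{c''}=\tau_{c'}+z_e,\qquad \tau_c=\tau_{c'}+\phi(z_e).
\end{equation}
The reverse happens at the other two vertices of the quadrilateral, and the
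remaining corner operators do not change. Triangulations containing given
arcs are connected by flips preserving these arcs \cite{Hat}. So $\tau_c$
depends only on the corner.

For an edge $e$ joining cusps put $\Lambda_e=-(\tau_c+\tau_{c'})/2$, where
$c,c'$ are the corners at the ends of $e$ in an adjacent triangle. Both
adjacent triangles give the same operator, and flips of other edges preserve
it. We have $\{\Lambda_e,z_f\}=-\delta_{ef}$ for interior $f$. For a boundary
edge $\Lambda_e=-k_q/2$, where $q$ is the cusp at which $e$ comes last. In a
triangle whose vertices are cusps, $\tau_c=\Lambda_e-\Lambda_a-\Lambda_b$.

The simple oriented ideal arcs issuing from $p$, including the two boundary
edges, are linearly ordered. A \emph{cut} is a partition of this ordered set
into a nonempty lower part and a nonempty upper part. Cuts form a compact
totally disconnected space. Write $[a,b]$ for the set of cuts between arcs
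$a<b$. We identify a corner with the set of cuts between its sides. A cut is
\emph{rational} if it is adjacent to an arc, and \emph{irrational} otherwise.
The \emph{sector} of a loop at $p$ is the interval between its two
orientations. The lowest and highest cuts of the sector are the \emph{gaps} of
the loop.

\begin{lemma}\label{top}
\itm{A.1} If $a<b$, there is a chain $a=a_0<\dots<a_k=b$ in which consecutive
arcs do not cross. If $a$ and $b$ end at cusps, so do all the $a_i$. In
particular, $[a,b]$ is a finite disjoint union of corners.
\itm{A.2} A rational cut is a gap or a corner opposite to a boundary edge.
\itm{A.3} If $\Sigma$ is obtained by cutting $\Sigma'$ along an arc, a gap of
$\Sigma$ is a single cut of $\Sigma'$.
\end{lemma}

\noindent{\bf Proof.} Use geodesic representatives. If $a$ crosses $b$, follow
$a$ to its first crossing and turn along $b$ towards the upper side. This
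gives an arc $a_1$ with $a<a_1\le b$. It does not cross $b$, and it crosses
$a$ fewer times than $b$ does. Induction gives {\bf A.1}.

The cuts adjacent to an arc ending at a hole are the gaps of the loop around
that arc. Let $a$ end at a cusp. Cut along $a$ and consider the boundary
circle on one side of it. If this circle has one cusp, the adjacent cut is a
gap of $a$. Otherwise, by orientability, the next edge of the circle is a
boundary edge of $\Sigma$, and it spans a triangle with $a$. This proves
{\bf A.2}.

Let a loop lift to the geodesic from $\tilde p$ to $\gamma\tilde p$. A
geodesic from $\tilde p$ to a point strictly between $\gamma\tilde p$ and
$\lim\gamma^k\tilde p$ crosses its $\gamma$-translate, so it is not simple
(this is McShane's observation). If the loop bounds a once-holed monogon,
$\lim\gamma^k\tilde p$ is the end of an arc of the sector. Otherwise it is a
limit of such ends, obtained by twisting an arc of the sector along $\gamma$.
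This proves {\bf A.3}. \qed

\section{Von Neumann dimension. Density description.}

Let $\rho$ be a projective unitary representation of a countable group $\D$
on $H$. Write $Y^h=\rho(h)Y\rho(h)^{-1}$. A \emph{density} is a positive
operator $A$ with $\sum_{h\in\D}A^h=1$. We call $\rho$
\emph{square-integrable} if it has a density. This holds exactly when $H$
embeds in a multiple of the regular representation twisted by the cocycle of
$\rho$. The embedding is $\psi\mapsto(A^{1/2}\rho(h)^{-1}\psi)_h$.

For $Y\ge0$ commuting with $\rho$ put $\Tr_\D Y=\Tr(A^{1/2}YA^{1/2})$. Then
$\Tr_\D1=\Tr A$ is the usual von Neumann dimension.

\begin{prop}
\itm{T.1} $\Tr_\D$ does not depend on $A$, and $\Tr_\D(Y^*Y)=\Tr_\D(YY^*)$.
\itm{T.2} Let $A$ be a density, let $\D'\subset\D$, and let $Y\ge0$ commute
with $\rho(\D')$. Then
$\sum_{h\in\D/\D'}\Tr(A^{1/2}Y^hA^{1/2})=\Tr_{\D'}Y$.
\itm{T.3} Suppose that $\rho$ is square-integrable on subgroups $\D_i$, that
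$Y_i\ge0$ commutes with $\rho(\D_i)$, and that
$B=\sum_i\sum_{h\in\D/\D_i}Y_i^h$ is bounded and injective. Then $\rho$ is
square-integrable.
\end{prop}

\noindent{\bf Proof.} Let $A,A'$ be densities and let $Y$ commute with $\rho$.
The sum over $h$ of the squared Hilbert--Schmidt norms of
$A'^{1/2}\rho(h)YA^{1/2}$ equals both $\Tr(A^{1/2}Y^*YA^{1/2})$ and
$\Tr(A'^{1/2}YY^*A'^{1/2})$. This gives {\bf T.1}. For {\bf T.2}, note that
$\sum A^{h^{-1}}$, taken over representatives of $\D/\D'$, is a density for
$\D'$. For {\bf T.3}, let $A_i$ be a density for $\D_i$ and let $C_i$ be the
contraction $Y_i^{1/2}B^{-1/2}$. Then $\sum_iC_i^*A_iC_i$ is a density for
$\D$. \qed

\section{The dimension formula}

Sums of positive operators are always form sums. For a cusp $p$ put
$$
W_p=\sum_{c\text{ at }p}e^{\tau_c}.
$$
This is the potential of Goncharov and Shen \cite{GS}. By {\bf P.1} below it
does not depend on the triangulation, so it commutes with $\rho$.

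If $p$ is the only cusp on its circle, its first and last corner operators add
up to $k_p=0$. Hence $W_p\ge2$, and we define the \emph{length operator}
$\ell_p\ge0$ by $W_p=2\cosh(\ell_p/2)$. For a monogon with one hole of length
$l_j$ we have $W_p=2\cosh(l_j/2)$, and in this one case we put $\ell_p=l_j$.

Let $S$ have genus $g$, $n\ge1$ holes and no boundary. Let $a$ be a simple
ideal loop at the first hole. The cut surface $S\setminus a$ has two boundary
circles, each with one cusp. Since $z_a$ is determined by $l_1$ and the other
generators, $H(S,l)=H(S\setminus a)$. The two circles give operators
$\ell_a,\ell'_a$ on $H(S,l)$, which commute by {\bf H.2} below. They quantize
the lengths of the two geodesics that bound a pair of pants together with the
first hole. Put
$$
G(x,l)=\int_{-1/2}^{1/2}\phi'(tl-x/2)\,dt
$$
and
$$
K_a=\begin{cases}
G(\ell'_a+l_j,\,l_1)+G(\ell'_a-l_j,\,l_1)&
\text{if $a$ bounds a monogon with the single hole $j$},\\
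2G(\ell_a+\ell'_a,\,l_1)&\text{otherwise}.
\end{cases}
$$
In the first case $\ell_a'$ belongs to the side opposite to the monogon.

Let $d\nu(s)=s\,ds/(8\pi^2\hbar)$ on $\RR_+$. Put $V_{0,3}=1$ and
$V_{1,1}(l)=\int G(2s,l)\,d\nu(s)$. For $2g-2+n\ge2$ and
$L=\{l_2,\dots,l_n\}$ put
\begin{align}
V_{g,n}(l_1,L)={}&\iint G(s+s',l_1)\Big(V_{g-1,n+1}(s,s',L)\notag\\
&\qquad+\sum V_{g_1,|L_1|+1}(s,L_1)V_{g_2,|L_2|+1}(s',L_2)\Big)
d\nu(s)\,d\nu(s')\label{rec}\\
&+\sum_{j=2}^n\int\big(G(s+l_j,l_1)+G(s-l_j,l_1)\big)
V_{g,n-1}(s,L\setminus l_j)\,d\nu(s).\notag
\end{align}
The inner sum runs over $g_1+g_2=g$ and $L_1\sqcup L_2=L$. Terms containing a
$V_{g',n'}$ with $g'<0$ or $2g'-2+n'\le0$ are omitted. With $\hbar=b^2$ and
$l_i=4\pi bP_i$, this is the recursion (2.13) of \cite{CEMR}.

Our main result is the following.

\begin{theorem}\label{main}
Let $n\ge1$, $2g-2+n>0$, $\hbar>0$ and $l\in\RR^n$.
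\itm{1.} If $(g,n)\ne(0,3)$, then $\sum_aK_a=1$ on $H(S,l)$. The sum runs over
the unoriented simple loops at the first hole and converges strongly.
\itm{2.} The representation $\rho$ of $\D(S)$ on $H(S,l)$ is
square-integrable, and its von Neumann dimension equals $V_{g,n}(l)$.
\end{theorem}

We list some consequences before turning to the proof.

\begin{corollary} Let $(g,n)\ne(0,3)$.
\itm{C.1} The matrix coefficients of $\rho$ tend to zero at infinity. Every
element of $\D(S)$ of infinite order acts with purely absolutely continuous
spectrum.
\itm{C.2} The commutant of $\rho$ is a factor of type {\rm II}$_1$. In
particular, $\rho$ has no irreducible subrepresentation.
\itm{C.3} The representations of $\D(S)$ attached to $(\hbar,l)$ and
$(\hbar',l')$ are projectively equivalent if and only if their cocycles are
cohomologous and their volumes $V_{g,n}$ are equal. For $(g,n)=(0,4)$ and
$(1,1)$, the number {\rm(\ref{ex})} alone is a complete invariant.
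\itm{C.4} As $\hbar\to0$, the dimension multiplied by
$(8\pi^2\hbar)^{3g-3+n}$ tends to the Weil--Petersson volume of the moduli
space.
\end{corollary}

\noindent{\bf Remarks.}

{\bf 1.} For $\phi(z)=\log(1+e^z)$, part 1 is Mirzakhani's identity. For the
torus with $l_1=0$ it reads $\sum_\gamma\phi'(-\ell_\gamma)=1/2$, which
quantizes McShane's $\sum_\gamma(1+e^{\ell_\gamma})^{-1}=1/2$.

{\bf 2.} In \cite{CF} the mapping classes may permute holes of equal length.
By {\bf T.2} and {\bf T.3}, part 2 holds for this larger group, with $V_{g,n}$
divided by the index of $\D(S)$.

\subsection{Properties of $G$ and of the corner operators}

Let $\sigma(z)=1/(1+e^{-z})$. Let $u,u'$ be independent random variables with
distribution function $\sigma$, and let $t$ be independent and uniform on
$[-1/2,1/2]$. The characteristic function of $u$ is $\pi\xi/\sinh\pi\xi$.
Differentiating the definition of $\phi$ twice shows that $\phi''$ is the
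density of $u'+\hbar u$. Hence
\begin{equation}\label{prob}
G(x,l)={\mathbb E}\,\sigma(tl+\hbar u-x/2)={\mathbb P}(2Z>x),
\qquad Z=tl+\hbar u+u'.
\end{equation}
In particular $G>0$ and $G(x,l)+G(-x,l)=1$.

Since $Z$ is symmetric, the integrals in (\ref{rec}) of even polynomials are
polynomials in the $l_j^2$ and the even moments of $Z$. So each $V_{g,n}$ is a
polynomial in the $l_i^2$. The value
${\mathbb E}Z^2=l^2/12+\pi^2(1+\hbar^2)/3$ gives (\ref{ex}).

\begin{prop}
\itm{P.1} Let $0<\kappa<1+1/\hbar$. In the situation {\rm(\ref{merge})}, the
forms of $e^{\kappa\tau_c}$ and $e^{\kappa\tau_{c'}}+e^{\kappa\tau_{c''}}$
have the same domain and bound each other up to constants. For $\kappa=1$ they
are equal. Moreover $e^{\tau_{c'}/2}\psi$ and $e^{\tau_{c''}/2}\psi$ are
obtained from $e^{\tau_c/2}\psi$ by applying functions of $z_e$ whose squared
moduli are $\sigma(-z_e)$ and $\sigma(z_e)$.
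\itm{P.2} Let $v,w$ be real linear combinations of the $z_e^T$, and let
$\psi\in\Dom e^{v/2}$. Then $\|e^{(v+w)/2}\psi\|=\|e^{w/2}e^{v/2}\psi\|$,
possibly with both sides infinite. Hence $\|e^{v/2}\psi\|^2$ is a convex
function of $v$.
\itm{P.3} For $\psi\in\Dom W_p^{1/2}$ there is a unique measure $\mu_\psi$ on
the cuts at $p$ with $\mu_\psi(c)=\|e^{\tau_c/2}\psi\|^2$ for all corners $c$.
\itm{P.4} For corners $c'\subset c$ there is a contraction $C_{c'c}$ with
$e^{\tau_{c'}/2}\psi=C_{c'c}e^{\tau_c/2}\psi$. If both are corners of a
surface $\Sigma_1$ obtained by cutting $\Sigma$ along an arc joining cusps,
then $C_{c'c}$ lies in the von Neumann algebra generated by the interior $z_f$
of $\Sigma_1$. This algebra and its elements $C_{c'c}$ are the same, up to
isomorphism, in $H(\Sigma)$ and in $H(\Sigma_1)$.
\end{prop}

\noindent{\bf Proofs.} For {\bf P.1}, by (\ref{br}) we may take $z_e=x$ and
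$\tau_{c'}=2\pi i\hbar\,d/dx$. Then $e^{\kappa\tau_{c'}/2}$ is the shift by
$i\pi\hbar\kappa$. Its domain is the Hardy space of the strip
$0<y<\pi\hbar\kappa$. The operators $\tau_c$ and $\tau_{c''}$ are conjugate to
$\tau_{c'}$ by $F(x)$ and $e^{x^2/4\pi i\hbar}$. The latter function has
squared modulus $e^{xy/\pi\hbar}$ at $x+iy$.

In the closed strip $\phi$ is holomorphic, it decays exponentially as
$x\to-\infty$, and $\phi(z)=z+\phi(-z)$. So $|F(x+iy)|^2$ is uniformly
comparable to $1+e^{xy/\pi\hbar}$. The difference equations for $\phi$ in
\cite[Sec.~4.1]{CF} give
\begin{equation}\label{mod}
|F(x+i\pi\hbar)|^2=1+e^x,\qquad |F(x-i\pi)|^2=(1+e^{x/\hbar})^{-1}.
\end{equation}
All the assertions of {\bf P.1} follow.

For {\bf P.2}, use a Schr\"odinger realization. The Gaussians
$e^{-|x|^2+a\cdot x}$, with $a$ complex, span a common invariant core for all
the $e^{v}$. On this core $e^{(v+w)/2}$ and $e^{v/2}e^{w/2}$ agree up to a
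phase. Take adjoints.

For {\bf P.3}, take a triangulation containing an arc $a$ and sum
$\|e^{\tau_c/2}\psi\|^2$ over the corners below $a$. By {\bf P.1} the sum
depends only on $a$. By {\bf A.1} it increases with $a$. It is therefore the
distribution function of a measure.

For {\bf P.4}, note that {\bf P.3} gives $e^{\tau_{c'}}\le e^{\tau_c}$. By the
L\"owner--Heinz inequality, $e^{it\tau_{c'}}e^{-it\tau_c}$ has a bounded
analytic continuation to $-1/2\le{\rm Im}\,t\le0$, whose value at $-i/2$ is
$C_{c'c}$. One can pass from $c$ to $c'$ within $\Sigma_1$ by steps of the two
kinds in (\ref{merge}). So for real $t$ this unitary is a product of functions
of interior generators of $\Sigma_1$, given by the same formula in both spaces.

In both spaces, every translation of these generators that preserves the hole
sums is implemented by a Weyl operator, because the boundary sums can be
restored by translating boundary generators. Hence the remaining central
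elements have a joint spectral measure equivalent to Lebesgue measure. By the
Stone--von Neumann theorem the two representations are quasi-equivalent. \qed

By {\bf A.1} and {\bf P.4}, for $B\subset c$ we have
$\mu_\psi(B)=\langle e^{\tau_c/2}\psi,\Pi_c(B)e^{\tau_c/2}\psi\rangle$. Here
$\Pi_c$ is a positive operator valued measure determined by the $C_{c'c}$. The
vectors $e^{\tau_c/2}\psi$ are dense. We call a set \emph{null} if all the
$\mu_\psi$ vanish on it. Thus a set of cuts of $\Sigma_1$ is null in
$H(\Sigma_1)$ if and only if its preimage is null in $H(\Sigma)$.

\subsection{Replacing a cusp by a hole}

We use the spectral theorem of Kashaev \cite{K2}, in the form proved by
Faddeev and Takhtajan \cite{FT}.

\begin{lemma}[\cite{K2,FT}]\label{kash}
Let $[y,r]=2\pi i\hbar$ on $L^2(\RR)$, let $W=e^{-r}+e^y+e^r$, and put
$\beta_0=\pi(1+\hbar)$. For $s>0$ let
$$
\Psi_s(y)=\int_{\RR+i0}e^{i(r-i\beta_0)^2/4\pi\hbar}\,
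F(r-\tfrac s2-i\beta_0)F(r+\tfrac s2-i\beta_0)\,e^{iry/2\pi\hbar}\,dr.
$$
For a continuous positive function $c_0$, the map
$f\mapsto\int_0^\infty c_0(s)f(s)\Psi_s\,ds$ is unitary onto $L^2(\RR)$ and
takes $2\cosh(s/2)$ to $W$. As $y\to-\infty$, $\Psi_s$ is a combination of
$e^{\pm isy/4\pi\hbar}$ with coefficients of equal modulus, up to an
exponentially small error. As $y\to\infty$, it is $O(e^{-\kappa y/2})$ for
every $\kappa<1+1/\hbar$.
\end{lemma}

The asymptotics come from shifting the contour and are locally uniform in $s$.
Wave packets of the $\Psi_s$ lie in the form domain of $W$, so the
self-adjoint operator of \cite{FT} is our form sum. We need two consequences.

First, put $W=2\cosh(\ell/2)$ and $\lambda=2r$. The wave operators
\begin{equation}\label{wave}
\Omega_\pm=\mathop{\rm s\mbox{-}lim}_{t\to\pm\infty}
e^{-it\ell^2}e^{it\lambda^2}1_{\pm\lambda>0}
\end{equation}
exist and map the subspaces $\pm\lambda>0$ unitarily onto the whole space.
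Indeed, in an evolving wave packet the square-integrable remainder of $\Psi_s$
disappears by the Riemann--Lebesgue lemma, and exactly one of the two plane
waves stays in $y<0$.

Second, in the $r$-representation $e^{y/2}\Psi_s$ is proportional to
$$
e^{ir^2/4\pi\hbar+r/2\hbar}F(r-\tfrac s2-i\pi)F(r+\tfrac s2-i\pi).
$$
By (\ref{mod}) this function has squared modulus
$(2\cosh(r/\hbar)+2\cosh(s/2\hbar))^{-1}$. Normalize it to a unit vector
$v_s$. Then $v_s$ is continuous for $s\ge0$, including $s=0$, and $|v_s|^2$ is
the density of $ts+\hbar u$. For $f$ of compact support in $\pm\lambda>0$,
\begin{equation}\label{vs}
e^{y/2}\Omega_\pm f=\int_0^\infty c_\pm(s)f(\pm s)v_s\,ds,
\qquad
\langle v_s,\sigma(r-x/2)v_s\rangle=G(x,s),
\end{equation}
where the functions $c_\pm$ are continuous and do not vanish.

For the rest of this subsection each boundary circle of $\Sigma$ has one cusp,
and $\Sigma$ is not a once-holed monogon. Fix a cusp $p$, with boundary edge
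$\partial$ and boundary twist $\theta$ moving arcs upwards. Write
$\ell=\ell_p$. Let $\Sigma^\circ$ be obtained by shrinking $\partial$ to a
hole.

We call a triangulation of $\Sigma$ a \emph{chart}. It contains a triangle
$(\partial,a',a'')$, where $a'$ is the first interior edge at $p$. Collapsing
this triangle gives a triangulation $T$ of $\Sigma^\circ$ with a distinguished
end of an edge $a$. Put $x_a=z_{a'}+z_{a''}$, and $x_e=z_e$ for the other
edges. The $x_e$ satisfy the relations of $T$. Their sum $\lambda$ at the new
hole is the difference of the last and first corner operators at $p$. So
$\{z_{a'},\lambda\}=2$, and $H(\Sigma)$ is the direct integral of the spaces
$H(\Sigma^\circ;\lambda)$ over $\lambda\in\RR$. Define $\Omega_\pm$ by
(\ref{wave}).

\begin{prop}
\itm{H.1} The operators $\Omega_\pm$ exist and are unitary from
$\pm\lambda>0$ onto $H(\Sigma)$. For each sign they give an identification
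$H(\Sigma)=\int_{s>0}^\oplus H(\Sigma^\circ;\pm s)\,ds$ in which $\ell=s$. The
resulting action of the generators of $\Sigma^\circ$ does not depend on the
chart, so $\D(\Sigma)$ acts in the fibres through $\D(\Sigma^\circ)$, up to
phases.
\itm{H.2} The length operators of all the cusps commute, and those of the
other cusps act as the length operators of the fibres. Up to a constant,
$\rho(\theta)=e^{i\ell^2/8\pi\hbar}$.
\itm{H.3} Each of the two extreme cuts at $p$ has mass
$\langle\psi,e^{-\ell/2}\psi\rangle$.
\itm{H.4} Let $S$ be obtained by shrinking all the boundary circles of
$\Sigma$, and suppose that part {\rm2} of Theorem~{\rm\ref{main}} holds for
$S$. Then $H(\Sigma)$ is square-integrable, and for bounded $f\ge0$
$$
\Tr_{\D(\Sigma)}f(\ell_1,\dots,\ell_k)=
\int f(s)\,V_S(s,l)\,d\nu(s_1)\cdots d\nu(s_k).
$$
For the annulus, $H(\Sigma)$ is square-integrable, the two length operators
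coincide, and $\Tr_{\D(\Sigma)}f(\ell)=\int f\,d\nu$.
\end{prop}

\noindent{\bf Proofs.} \emph{Change of chart.} A flip of an edge other than
$a',a''$ preserves $\lambda$ and $\Omega_\pm$, and it acts on the $x_e$ as the
flip of $T$. The flip of $a'$ preserves $T$ and moves the distinguished end to
the next edge $f$. By (\ref{flip}) it changes
\begin{equation}\label{root}
x_e\mapsto F(z_{a'})^{-1}x_eF(z_{a'}),\qquad
z_{a'}\mapsto F(z_{a'})^{-1}(z_{a'}+x_f)F(z_{a'}),
\end{equation}
where the second formula refers to the new first edge. We have
$e^{-it\lambda^2}F(z_{a'})e^{it\lambda^2}=F(z_{a'}-8\pi\hbar t\lambda)$. This
tends strongly to $1$ on $\pm\lambda>0$ as $t\to\pm\infty$. So the new wave
operators are $\Omega_\pm F(z_{a'})$, and $\Omega_\pm x_e\Omega_\pm^*$ is
unchanged.

All charts over $T$ are connected by these moves, and every flip of $T$ can be
made in some chart. It therefore suffices to prove existence and unitarity in
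one chart.

\emph{Existence.} The annulus has a chart with three corners at $p$. So does
the monogon $\Sigma_0(m,m')$ with two holes of lengths $m,m'$. In these charts
$W_p$ is the operator of Lemma~\ref{kash}, which proves {\bf H.1} in both
cases. For the annulus with interior edges $1,2$, both cusps have corner
operators $\pm(z_1+z_2)/2$ and $(z_1-z_2)/2$. So its two length operators
coincide.

Every other $\Sigma$ has a chart in which $a$ is a loop. We call it a
\emph{pants chart}. Put $X=-\Lambda_{a'}$ and $Y=-\Lambda_{a''}$. Then
$\{X,Y\}=1$, $\lambda=2(Y-X)$, and
$H(\Sigma)=L^2(\RR)\otimes H(\Sigma^\circ\setminus a)$. The corner operators
in the sectors of $a'$ and $a''$ are those of $\Sigma^\circ\setminus a$,
shifted by $X$ and $Y$. Hence
\begin{equation}\label{five}
W_p=e^{X-Y}+2\cosh(\ell_a/2)e^X+e^{X+Y}+2\cosh(\ell'_a/2)e^Y+e^{Y-X}.
\end{equation}
Given another cusp $q$, choose $a'$ to cut off an annulus containing $q$. Then
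$\ell_q=\ell_a$, and $\ell_a'$ acts on a different tensor factor. So $\ell_q$
commutes with $W_p$. Thus length operators commute on every surface under
consideration, and in particular on $\Sigma^\circ\setminus a$ for every loop
$a$.

Consequently, over the joint spectrum of $(\ell_a,\ell'_a)$, the operators
$X,Y,W_p$ are those of $\Sigma_0(\ell_a,\ell'_a)$. This proves {\bf H.1}. The
operators $\ell_a$, $\ell_a'$ and $\ell_q$ commute with $W_p$ and $\lambda$,
hence with $\Omega_\pm$. So they act in the fibres as the operators of the
same name.

\emph{The twist.} A full turn of moves (\ref{root}) is $\theta$. Up to
conjugation by a unitary $U$, it fixes the $x_e$ and adds $\lambda$ to
$z_{a'}$. It replaces $\Omega_\pm$ by $\Omega_\pm U^{-1}$. So we may take
$\rho(\theta)=Ue^{i\lambda^2/8\pi\hbar}$, and then
$$
\rho(\theta)\Omega_\pm=\Omega_\pm U^{-1}\rho(\theta)
=e^{i\ell^2/8\pi\hbar}\,\Omega_\pm .
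$$
This completes {\bf H.2}.

The exponentiated first corner operator of the $k$ times twisted chart is
$\rho(\theta)^ke^{-\lambda/2}\rho(\theta)^{-k}$. By {\bf H.1} it tends to
$e^{\ell/2}$ in the strong resolvent sense as $k\to\infty$. These forms
increase, so by monotone convergence they also converge as forms. By the proof
of {\bf A.3}, the corresponding corners exhaust all the cuts except the
highest. That cut therefore has mass $W_p-e^{\ell/2}=e^{-\ell/2}$. The last
corner and $k\to-\infty$ give the lowest cut. This proves {\bf H.3}.

\emph{The trace.} Apply {\bf H.1} at every cusp. The kernel of
$\D(\Sigma)\to\D(S)$ is the group $\ZZ^k$ of boundary twists. It acts by the
characters $e^{2\pi i\nu_j}$, where $\nu_j=s_j^2/16\pi^2\hbar$. A density for
$\ZZ^k$ is the projection onto the functions of $(\nu_j)$ that are constant on
the unit cubes of the integer lattice. Hence
$\Tr_{\ZZ^k}\int^\oplus Y(s)=\int\Tr Y(s)\prod d\nu(s_j)$. The same argument
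settles the annulus.

By measurable selection, choose a measurable field of densities $A(s)$ for
$\D(S)$. The translates of $\int^\oplus A(s)$ over $\D(\Sigma)/\ZZ^k$ add up
to $1$. Now {\bf T.3} gives square-integrability, and {\bf T.2} applied to
$\int^\oplus f(s)A(s)$ gives the formula. \qed

\subsection{Proof of Theorem \ref{main} and its corollaries}

Call an arc \emph{peripheral} if it is a boundary edge or cuts off a disc
without holes. There are finitely many peripheral arcs. Cutting along a
nonperipheral arc joining cusps gives components with smaller $N$.

Call a triangle $\Delta$ \emph{admissible} if its vertices are cusps, it has a
distinguished corner (the apex) at $p$, and at least one of its edges is not
peripheral. We identify $\Delta$ with its apex corner. Let
$\tau_1,\tau_2,\tau_3$ be its corner operators, with $\tau_1$ at the apex. Its
base and its two sides have
$$
\Lambda=-\tfrac12(\tau_2+\tau_3),\qquad
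\Lambda'=-\tfrac12(\tau_1+\tau_2),\qquad
\Lambda''=-\tfrac12(\tau_1+\tau_3).
$$

We prove the following statements together, by induction on $N$.

\itm{S.1} Suppose that the circle of $p$ has at least two cusps. There are
$\varepsilon>0$ and a set of vectors $\psi\in\Dom W_p^{1/2}$ such that
\begin{equation}\label{sum}
\sum_{\Delta\text{ admissible}}
\big\|e^{\varepsilon(v-\Lambda/4)/2}e^{\tau_1/2}\psi\big\|^2<\infty
\qquad\text{for }v=0,\ \pm\tau_1,\ \tau_2,\ \tau_3,
\end{equation}
and such that for each corner $c$ at $p$ the vectors $e^{\tau_c/2}\psi$ span a
dense subspace.
\itm{S.2} For every surface and every cusp, the set of irrational cuts is null.
\itm{S.3} Part 1 of Theorem~\ref{main} holds.
\itm{S.4} Part 2 of Theorem~\ref{main} holds.
\medskip

A disc with at most one hole has finitely many arcs and no admissible
triangles. For $(g,n)=(0,3)$ the space is one-dimensional and the group is
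trivial. We exclude these cases, and we assume all four statements for smaller
$N$.

\medskip\noindent{\bf Proof of S.1.} Fix an admissible $\Delta$. Consider each
component of $\Sigma\setminus\Delta$ that is not a disc. At each of its
boundary circles with several cusps, draw a loop cutting off a polygon.
Triangulate these polygons and the disc components. Let $\cal E$ consist of
the resulting arcs, the edges of $\Delta$, and the boundary edges.

The set $\cal E$ divides $\Sigma$ into triangles and pieces $\Sigma_i$. Each
piece has smaller $N$ and one cusp on each boundary circle. The stabilizer of
$\Delta$ is $\D_\Delta=\prod\D(\Sigma_i)$. The interior generators of
$\Sigma_i$ have no centre besides the hole sums, so
$$
H(\Sigma)=H_0\otimes\bigotimes_iH(\Sigma_i).
$$
The $\Lambda_e$ with $e\in\cal E$ commute with these generators. They are
linearly independent modulo the hole sums, as one sees by bracketing with the
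interior $z_f$ and using the independence of the $k_v$. Counting edges shows
that they act irreducibly on $H_0$. The group $\D_\Delta$ acts on the other
factors, and it is square-integrable by {\bf H.4}.

The full group $\D=\D(\Sigma)$ is square-integrable as well. Indeed, the proof
of {\bf A.2}, applied to a nonperipheral arc from $p$ to a cusp, gives an
admissible triangle whose base is a boundary edge. Its translates are distinct
cuts. So the translates of the injective operator
$W_p^{-1/2}e^{\tau_1}W_p^{-1/2}$ add up to at most $1$, and {\bf T.3} applies.
Let $A$ be a density.

Fix $1<\kappa<1+1/\hbar$ and consider the invariant operator
$$
Q=1+W_p^\kappa+\sum_qW_q+\sum_{e\subset\partial\Sigma}e^{\Lambda_e}.
$$
Take the real vector space freely spanned by the $\Lambda_e$, $e\in\cal E$,
and by the length operators of the pieces other than once-holed monogons. Let
$\cal C$ be the set of its elements $w$ for which $e^{w/2}Q^{-1/2}$ is
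bounded. The length operators commute with all these generators, so {\bf P.2}
applies and $\cal C$ is convex. It contains $0$ and the following elements:
\begin{itemize}
\item $\tau_c$, for each corner of the triangles of the decomposition;
\item $\ell_e/2-\Lambda_e$ and $-\ell_e$, for each boundary loop $e$ of a
piece (just $-\Lambda_e$ for a once-holed monogon);
\item $\Lambda_e$, for each boundary edge of $\Sigma$.
\end{itemize}
For the second item, note that the sector of $e$ contributes
$2\cosh(\ell_e/2)e^{-\Lambda_e}$ to some $W_q$.

The set $\cal C$ also contains $\kappa\tau_1$. Indeed, $W_p$ is the
exponential of a single corner operator in a triangulation where the two
boundary edges at $p$ bound a triangle. Applying {\bf P.1} along a sequence of
flips gives $e^{\kappa\tau_1}\le{\rm const}\cdot W_p^\kappa$.

We claim that $w_0=\tau_1+\tau_2+\tau_3$ is interior to the cone generated by
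the listed elements. Let $\chi$ be a linear functional that is nonpositive on
them and vanishes on $w_0$. Then $\chi(\Lambda_e)=0$ on the edges of $\Delta$.
The numbers $\chi(\Lambda_e)$ satisfy the triangle inequalities in each
triangle, and $0\le\chi(\ell_e)\le2\chi(\Lambda_e)$ on the boundary loops of
the pieces. So they are all nonnegative, and they vanish on the boundary edges.
In each polygon they thus vanish on all sides but at most one. By the triangle
inequalities they vanish on the whole polygon. Hence $\chi=0$, and the claim
follows.

Small positive multiples of $w_0$ are therefore interior to $\cal C$. Since
$\kappa>1$, for small $\varepsilon$ the same holds for
$$
w=\tau_1+\varepsilon(v-\Lambda/4)
=(1-\varepsilon/8)\tau_1+\varepsilon v+(\varepsilon/8)w_0 .
$$
Put $M^2=e^{\delta\sum\ell_e}\sum_{e\in\cal E}\cosh\delta\Lambda_e$. For small
$\delta>0$, {\bf P.2} shows that $Me^{w/2}Q^{-1/2}$ is bounded. This operator
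commutes with $\D_\Delta$.

On $H_0=L^2(\RR^d)$ the operator $\sum\cosh\delta\Lambda_e$ dominates, by
convexity, a multiple of $1+|x|^k+|i\nabla|^k$ for every $k$. So its inverse
is of trace class. The volumes in {\bf H.4} are polynomials, and hence
$\Tr_{\D_\Delta}M^{-2}<\infty$. By {\bf T.1},
$$
\Tr_{\D_\Delta}\big(Q^{-1/2}e^wQ^{-1/2}\big)<\infty .
$$

There are finitely many orbits of admissible triangles. So {\bf T.2} and
{\bf P.2} give (\ref{sum}) for all $\psi=Q^{-1/2}\rho(h)A^{1/2}\eta$. The
vectors $\rho(h)A^{1/2}\eta$ span a dense subspace. The bounded operator
$e^{\tau_c/2}Q^{-1/2}$ has dense range, since its range contains the Gaussians
of a triangulation containing $c$. \qed

\noindent{\bf Proof of S.2.} If $p$ is the only cusp on its circle, glue a
triangle to its boundary edge. A new arc that issues into $\Sigma$ crosses
this edge, so it lies inside a corner of $\Sigma$ opposite to the edge. Hence
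the preimage of an irrational cut of $\Sigma$ is irrational. By {\bf P.4} we
may assume that the circle of $p$ has at least two cusps.

Let $a$ be a nonperipheral arc joining cusps. By induction and {\bf P.4},
almost every cut of $\Sigma$ projects to a rational cut of $\Sigma\setminus
a$. By {\bf A.2} and {\bf A.3} we conclude:
\begin{equation}\label{cover}
\text{almost every irrational cut lies in a triangle with apex $p$ and base $a$.}
\end{equation}
These triangles are distinct cuts of $\Sigma\setminus a$, so they are disjoint
as sets of cuts.

An irrational cut has no nearest arc on either side. By {\bf A.1}, it lies
between noncrossing arcs $a<b$ that end at cusps and have no peripheral arc
between them or equal to them. By (\ref{cover}), it suffices to treat the
irrational cuts in an admissible triangle $\Delta_0\subset[a,b]$.

Define the \emph{children} of a triangle $\Delta\subset\Delta_0$ to be the
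triangles contained in $\Delta$ whose base is one of the two sides of
$\Delta$. Label each child by that side. Give weight $2^{-k}$ to each line of
descent of length $k$ from $\Delta_0$. This describes a random walk which
tosses a coin to choose a side, and then follows the cut until it hits that
side.

A line of descent is determined by its last triangle and its labels. Triangles
decrease strictly along a line. So the label sequences leading to a given
triangle are not prefixes of one another, and their total weight, over all
$k$, is at most $1$.

Take $\psi$ as in {\bf S.1} and put $\psi_\Delta=e^{\tau_1/2}\psi$. For
$f\ge0$ and a linear combination $w$ of $\tau_1,\tau_2,\tau_3$, write
$$
E_kf(w)=2^{-k}\sum\langle\psi_\Delta,f(w)\psi_\Delta\rangle,
$$
where $\Delta$ runs over the ends of the lines of length $k$.

If $\Delta'$ is a child of $\Delta$ with base $e$, then
$\psi_{\Delta'}=C_{\Delta'\Delta}\psi_\Delta$. By {\bf P.4},
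$C_{\Delta'\Delta}$ commutes with $\Lambda_e$. By {\bf P.3}, the sum of
$C_{\Delta'\Delta}^*C_{\Delta'\Delta}$ over these children is at most $1$.
Therefore
\begin{equation}\label{step}
E_{k+1}f(\Lambda)\le\tfrac12E_kf(\Lambda')+\tfrac12E_kf(\Lambda'').
\end{equation}
In particular $E_k1$ decreases to a limit $m_\infty$. By (\ref{cover}),
$m_\infty$ is at least the $\mu_\psi$-measure of the irrational cuts in
$\Delta_0$. We show that $m_\infty=0$.

Write $x^+=\max(x,0)$, and put $u_k(R)=E_k\min(\Lambda^+,R)$. By (\ref{sum})
and the bound on the weights,
\begin{equation}\label{sum2}
\sum_kE_ke^{\varepsilon(v-\Lambda/4)}<\infty .
\end{equation}
The case $v=0$ shows that $\Lambda$ escapes to $+\infty$. Thus $u_k(R)\to
Rm_\infty$ for each $R>0$.

On the other hand, a step of the walk shortens the base on average. If
$\tau_1,\tau_2,\tau_3$ are real numbers, then
$$
\Lambda'^++\Lambda''^+\le|\tau_1|+\Lambda+\tfrac12(\tau_2^++\tau_3^+)
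\le\tfrac32\Lambda^++\sum_v(v-\Lambda/4)^+,
$$
where $v$ runs over $\pm\tau_1,\tau_2,\tau_3$. By concavity,
\begin{equation}\label{drift}
\tfrac12\min(\Lambda'^+,R)+\tfrac12\min(\Lambda''^+,R)
\le\min(\tfrac34\Lambda^+,R)+\sum_v(v-\Lambda/4)^+ .
\end{equation}

To apply this to operators, take an auxiliary space with linear operators
$\eta_i$ whose commutators are opposite to those of the $\tau_i$. Tensor
$\psi_\Delta$ with a Gaussian unit vector in that space. The operators
$\tau_i+\eta_i$ commute, so they satisfy (\ref{drift}). The distribution of
each linear combination has only been convolved with a Gaussian. There are
finitely many possible commutator matrices, so finitely many Gaussians occur.
Each term of (\ref{drift}) is a $1$-Lipschitz function of one linear
combination. Hence (\ref{drift}) holds for expectations in $\psi_\Delta$, up
to an error ${\rm const}\cdot\|\psi_\Delta\|^2$ with a constant independent of
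$\Delta$ and $R$.

By (\ref{sum2}), the quantities $E_k(v-\Lambda/4)^+$ are bounded. So
(\ref{step}) gives
$$
u_{k+1}(R)\le\tfrac34u_k(\tfrac43R)+C,
$$
with $C$ independent of $k$ and $R$. Iteration yields
$$
u_k(R)\le E_0\min\big((3/4)^k\Lambda^+,R\big)+4C .
$$
By dominated convergence $Rm_\infty\le4C$ for every $R$. Hence $m_\infty=0$.

The value of $\Pi_{\Delta_0}$ on the irrational cuts is a positive operator,
and we have shown that it annihilates all the vectors $\psi_{\Delta_0}$. They
span a dense subspace, so this operator is zero. \qed

\noindent{\bf Proof of S.3.} Let $\Sigma$ be obtained from $S$ by opening the
first hole into a boundary circle with one cusp $p$. We average the measure on
the cuts at $p$ so as to obtain a measure on each fibre of {\bf H.1}.

A loop $a$ of $S$ gives two $\theta$-orbits of loops of $\Sigma$, those of
$a'$ and $a''$. Their sectors alternate. Consecutive sectors are separated by
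a corner opposite to $\partial$. Call a sector with its two gaps removed an
\emph{exit}. It is empty if the loop bounds a once-holed monogon. Let $B_a$
consist of the gaps of these loops and the corners between them. Equivalently,
$B_a$ is the complement of the exits among the non-extreme cuts. By {\bf A.2},
the sets $B_a$ partition the non-extreme rational cuts.

\emph{The model surface.} Take a pants chart for $a$, and put $m=\ell_a$,
$m'=\ell'_a$. In $\Sigma_0(m,m')$ let $b$ and $f$ be the folded edges inside
$a'$ and $a''$. The corners inside these loops have operators $X\mp m/2$ and
$Y\mp m'/2$. Flip $a'$, whose generator is $Y-m/2$. Then flip $a''$, and then
$f$. In the resulting chart the only interior edges at $p$ are $b$ and $\theta
b$. The corner operators are $-r,y,r$, as in Lemma~\ref{kash}.

By the hole relations, the other two interior edges of this chart have
generators $(m-m')/2-r$ and $m'$. Flipping them back recreates first $f$ and
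then $a''$, with generators
$$
\alpha=r-(m-m')/2,\qquad\beta=r-(m+m')/2 .
$$
By {\bf P.1}, the corners $Y-m'/2$ and $Y+m'/2$ receive the fractions
$\sigma(-\alpha)\sigma(\beta)$ and $\sigma(\alpha)\sigma(-\beta)$ of the
corner $y$. Subtracting, we get an identity of forms on $\Dom W_p^{1/2}$:
\begin{equation}\label{exit}
2\sinh(m'/2)\,e^Y=e^{y/2}\big(\sigma(\alpha)-\sigma(\beta)\big)e^{y/2}.
\end{equation}

The last two flips only add functions of $r,m,m'$ to the corner operators.
Hence $y=UXU^{-1}$ and $2r=U\lambda U^{-1}$ with
$U=F(Y-m/2)^{-1}\omega(\lambda,m,m')$, where $\omega$ is a continuous function
of modulus one. By the change of chart rule, the wave operators of the pants
chart are $U\Omega^0_\pm\omega^{-1}$. Here $\Omega_\pm^0$ are the wave
operators of $e^{-\lambda/2}+e^X+e^{\lambda/2}$.

Through (\ref{five}), all these operators act on $H(\Sigma)=L^2(\RR)\otimes
H(S\setminus a)$. We use $\Omega_+$; the case of $\Omega_-$ is identical.
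Formula (\ref{vs}) becomes
\begin{equation}\label{ws}
e^{y/2}\Omega_+\psi=\int_0^\infty c_+(s)\,I_s\psi(s)\,ds,\qquad
I_s\eta=U\big(v_s\otimes\omega(s,\ell_a,\ell'_a)^{-1}\eta\big).
\end{equation}
The $I_s$ are isometries from $H(S\setminus a)$ to $H(\Sigma)$, and they are
strongly continuous for $s\ge0$.

\emph{Averaging.} Let $J$ be the set of cuts above the lower gap of $a'$, up
to and including the $\theta$-translate of that gap. It is a fundamental
domain for $\theta$ on the non-extreme cuts. By {\bf H.3}, or directly for a
once-holed monogon, the cuts below $J$ have total mass $e^{X-Y}+e^{X-m/2}$.
This is the mass below $b$ in the model. By {\bf H.2}, $\rho(\theta)$ is also
the same as in the model. So $J$ has mass $e^y$, and
$$
\mu_\psi(B)=\langle e^{y/2}\psi,\Pi(B)e^{y/2}\psi\rangle\qquad(B\subset J)
$$
for a positive operator valued measure $\Pi$ with $\Pi(J)=1$.

For a $\theta$-invariant set $B$ put $P_s(B)=I_s^*\Pi(B\cap J)I_s$. By
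{\bf S.2},
\begin{equation}\label{one}
\sum_{\tilde a}P_s(B_{\tilde a})=1\qquad\text{for every }s\ge0,
\end{equation}
where $\tilde a$ runs over all the loops at the first hole. For $\psi$ of
compact support in $s>0$, formula (\ref{ws}) and Plancherel's theorem give
\begin{equation}\label{av}
\int_\RR\mu_{e^{it\ell}\Omega_+\psi}(B\cap J)\,dt
=2\pi\int_0^\infty|c_+(s)|^2\langle\psi(s),P_s(B)\psi(s)\rangle\,ds .
\end{equation}
The same formula holds with $B\cap J$ replaced by any Borel subset of $J$.
Since $\rho(\theta)$ multiplies $\psi(s)$ by a phase, the left side does not
change when such a subset is moved by a power of $\theta$. So the left side of
(\ref{av}) is the same for all fundamental domains. Hence the operator
$\int^\oplus P_s(B)\,ds$ on $H(\Sigma)$ does not depend on the pants chart.

We may therefore compute it for $B_a$ in the charts belonging to $a$. If $a''$
does not bound a once-holed monogon, {\bf H.3} shows that its exit has mass
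$2\sinh(m'/2)e^Y$. By (\ref{exit}) and (\ref{vs}), the orbit of this exit has
$$
P_s=G(m-m',s)-G(m+m',s).
$$
The chart at the other end of $a$ gives the exit of $a'$, with $m$ and $m'$
interchanged. Subtract the nonempty exits from $1$ and use
$G(x,s)+G(-x,s)=1$. We obtain $P_s(B_a)=K_a$ on $H(S;s,l_2,\dots,l_n)$ for
almost every $s>0$.

\emph{All values of $l_1$.} Fix one pants chart, which identifies all the
fibres with one Hilbert space. Each $P_s(B_{\tilde a})$ is weakly continuous
for $s\ge0$. So is each $K_{\tilde a}$. Indeed, by (\ref{flip}) the generators
of any triangulation are obtained from fixed operators by adding constants
linear in $s$ and conjugating by a strongly continuous unitary. On
$S\setminus\tilde a$ the added constants are implemented by Weyl operators.

Thus $P_s(B_{\tilde a})=K_{\tilde a}$ for all $s\ge0$, and (\ref{one}) is the
required identity for $l_1\ge0$. Since $G$ is even in its second argument, the
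same proof with $\Omega_-$ gives it for $l_1\le0$. \qed

\noindent{\bf Proof of S.4.} Write each term $2G(\ell_a+\ell'_a,l_1)$ of
{\bf S.3} as two equal terms, one for each orientation of $a$. Orient the
loops that bound a once-holed monogon so that the monogon is on the left. The
stabilizer of an oriented loop $a$ is $\D(S\setminus a)$. It is
square-integrable by {\bf H.4} and induction. So $\rho$ is square-integrable
by {\bf T.3}. By {\bf T.2}, its dimension is the sum over the orbits of
oriented loops of the $\D(S\setminus a)$-traces of the corresponding terms.

If $g>0$, there is one orbit of nonseparating loops. There is one orbit of
separating loops for each ordered splitting of the genus and of the remaining
holes. Among these, the loops around a single hole contribute one orbit for
each $j\ge2$. By {\bf H.4} the traces are exactly the terms of (\ref{rec}).
For $(g,n)=(1,1)$ the surface $S\setminus a$ is an annulus, and the trace is
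$\int G(2s,l_1)\,d\nu(s)$. This completes the induction and proves
Theorem~\ref{main}. \qed

\noindent{\bf Proof of the corollaries.} The assertions of {\bf C.1} hold for
multiples of the twisted regular representation, and they pass to
subrepresentations.

An element of $\D(S)$ with finite conjugacy class commutes with a power of
every Dehn twist, so it fixes every simple closed curve. Such a pure mapping
class is trivial, except for $-1\in SL(2,\ZZ)$ when $(g,n)=(1,1)$; see
\cite[Sec.~3.4]{FM}. That element fixes all the $z_e$ and so acts by a scalar.
In this case we pass to $PSL(2,\ZZ)$, which doubles the dimension.

The twisted group von Neumann algebra is therefore a II$_1$ factor. Modules
over a II$_1$ factor are classified by their dimension, and a nonzero module
of finite dimension has a II$_1$ factor as its commutant. This proves
{\bf C.2} and the first part of {\bf C.3}. The second part follows because
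$H^2(\,\cdot\,,U(1))$ vanishes for the free group $\D(S_{0,4})$ and for
$PSL(2,\ZZ)$.

After the rescaling in {\bf C.4}, the parameter $\hbar$ enters (\ref{rec})
only through the moments of $Z$ in (\ref{prob}). At $\hbar=0$ we get
Mirzakhani's recursion \cite{Mir}, with the orbifold normalization
$(l^2+4\pi^2)/48$ for the torus. \qed

\begin{thebibliography}{99}
\bibitem{AS} M.~Atiyah, W.~Schmid, A geometric construction of the discrete
series for semisimple Lie groups, Invent. Math. 42 (1977).
\bibitem{BGKRX} G.~Baverez, C.~Guillarmou, A.~Kupiainen, R.~Rhodes, Y.~Xie,
Virasoro conformal blocks and modular functor from Liouville CFT,
arXiv:2610.03540.
\bibitem{BS} J.~Birman, C.~Series, Geodesics with bounded intersection number
on surfaces are sparsely distributed, Topology 24 (1985).
\bibitem{CF} L.~Chekhov, V.~V.~Fock, Quantum Teichm\"uller space, Theor. Math.
Phys. 120 (1999).
\bibitem{CEMR} S.~Collier, L.~Eberhardt, B.~M\"uhlmann, V.~A.~Rodriguez, The
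Virasoro minimal string, arXiv:2309.10846.
\bibitem{FT} L.~D.~Faddeev, L.~A.~Takhtajan, On the spectral theory of one
functional-difference operator from conformal field theory, arXiv:1408.0307.
\bibitem{FM} B.~Farb, D.~Margalit, A primer on mapping class groups, Princeton
University Press, 2012.
\bibitem{FG} V.~V.~Fock, A.~B.~Goncharov, The quantum dilogarithm and
representations of quantum cluster varieties, Invent. Math. 175 (2009).
\bibitem{GS} A.~B.~Goncharov, L.~Shen, Quantum geometry of moduli spaces of
local systems and representation theory, arXiv:1904.10491.
\bibitem{GSun} A.~B.~Goncharov, Z.~Sun, Exponential volumes of moduli spaces
of hyperbolic surfaces, arXiv:2411.01615.
\bibitem{Har} J.~Harer, The virtual cohomological dimension of the mapping
class group of an orientable surface, Invent. Math. 84 (1986).
\bibitem{Hat} A.~Hatcher, On triangulations of surfaces, Topology Appl. 40
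(1991).
\bibitem{HS} Y.~Huang, Z.~Sun, McShane identities for higher Teichm\"uller
theory and the Goncharov--Shen potential, arXiv:1901.02032.
\bibitem{K1} R.~M.~Kashaev, Quantization of Teichm\"uller spaces and the
quantum dilogarithm, Lett. Math. Phys. 43 (1998).
\bibitem{K2} R.~M.~Kashaev, On the spectrum of Dehn twists in quantum
Teichm\"uller theory, in: Physics and Combinatorics 2000, World Scientific,
2001.
\bibitem{Kim} H.~K.~Kim, Irreducible self-adjoint representations of quantum
Teichm\"uller space and the phase constants, arXiv:2001.06802.
\bibitem{McS} G.~McShane, Simple geodesics and a series constant over
Teichm\"uller space, Invent. Math. 132 (1998).
\bibitem{Mir} M.~Mirzakhani, Simple geodesics and Weil--Petersson volumes of
moduli spaces of bordered Riemann surfaces, Invent. Math. 167 (2007).
\bibitem{SS} G.~Schrader, A.~Shapiro, The algebraic modular functor conjecture
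in type $A_n$ quantum Teichm\"uller theory, arXiv:2509.03820.
\bibitem{T} J.~Teschner, An analog of a modular functor from quantized
Teichm\"uller theory, arXiv:math/0510174.
\end{thebibliography}

\end{document}
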